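\documentclass[10pt,journal]{IEEEtran}
\usepackage{cite,amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{claim}{Claim}
\newtheorem{defn}{Definition}
\newtheorem{exa}{Example}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\CI}{C_{\mathrm{I}}}
\newcommand{\CF}{C_{\mathrm{F}}}
\newcommand{\Qs}{Q_\star}
\newcommand{\tv}{\mathrm{TV}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\avg}[1]{\langle #1\rangle}

\begin{document}

\title{Interactive Communication:\\
Capacity Bounds and the Cost of Losing Synchronism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two parties, who take turns sending one bit each, wish to carry out their
conversation over a binary symmetric channel with crossover probability
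$\eps$ and no feedback. Rate is the length of the conversation divided by
the number of channel uses spent on it. Haeupler showed in 2014 that a rate
$1-O(\sqrt\eps)$ is achievable, and conjectured that this is optimal.

The conjecture is proved here. For every $\eps\in(0,1/2)$, no rate above
$1-c\sqrt\eps$ times the Shannon capacity is achievable, where $c>0$ is an
absolute constant. The bound holds even if the parties share randomness and
decide adaptively when to speak. Hence interaction has a cost at every noise
level, and its relative size is of order $\sqrt\eps$. The proof adapts an
idea from asynchronous communication: signals sent at nearly full rate look
like noise, so a loss of synchronism goes unnoticed for a long time.
\end{abstract}

\section{Introduction}

\IEEEPARstart{I}{n} one-way communication, what the transmitter has to say
does not depend on the channel noise, and errors can be corrected long after
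they occur. A conversation is different, since each reply depends on what
was heard before it. After one unnoticed error the two parties are holding
different conversations, and what they say is useless until they find out.

Schulman \cite{Sch} showed that any conversation can nevertheless be
simulated over a binary symmetric channel at a positive rate. The largest
such rate is the interactive capacity. We study it in the basic case of
\emph{alternating} protocols, in which the parties take turns sending one
bit. For a survey of the area we refer to \cite{Gel}.

A natural strategy is to converse as if there were no noise, to compare
short checks every $m$ bits, and to go back when the checks disagree. If the
crossover probability is $\eps$, the checks cost a fraction of order $1/m$
of the channel uses, and the repeated portions a fraction of order $\eps m$.
This suggests a loss of order $\sqrt\eps$, which is much larger than the
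one-way loss $h(\eps)\approx\eps\log(1/\eps)$.

Kol and Raz \cite{KR} achieved the rate $1-O(\sqrt{h(\eps)})$ for
alternating protocols. They also proved an upper bound
$1-\Omega(\sqrt{h(\eps)})$, for a protocol with long turns and for
simulations with a predetermined order of speaking. Haeupler \cite{Hae} then
achieved $1-O(\sqrt\eps)$ for alternating protocols, which shows that the
bound of \cite{KR} does not extend to them. He conjectured that
$1-\Theta(\sqrt\eps)$ is the optimal rate under random noise.

Later work has addressed neighboring questions. The loss drops to order
$h(\eps)$ if the channel has feedback \cite{GH}, or if the turns are long
enough \cite{HV}. If the protocol may have an arbitrary order of speaking,
the rate stays bounded away from one as $\eps\to0$ \cite{EKPS}. At every
noise level, a fraction $0.0302$ of the Shannon capacity is achievable
\cite{BKOS}. For alternating protocols, however, we know of no earlier
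converse beyond Shannon's bound $1-h(\eps)$.

The difficulty is that a general scheme need not have recognizable checks.
It may blend synchronization with information, and such blending can be
strictly better than separating the two. This was shown by Tchamkerten,
Chandar, and Wornell \cite{TCW} for asynchronous communication, where a
receiver has to notice a codeword that arrives at an unknown time in a
stream of noise.

The same paper supplies the idea that we use. A receiver can tell a
transmission from noise only insofar as the code biases the channel output
away from the noise distribution. If noise has the capacity-achieving output
distribution, this bias must be paid for in rate \cite[Corollary~2]{TCW}. A
change of measure then shows that an insufficient bias leads to misses, which
are rare but cause such long delays that they determine the rate
\cite[proof of Theorem~3]{TCW}. In our problem the role of noise is played by
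a party who has lost track of the conversation, and a miss is an error that
goes unnoticed.

Our results are as follows.
\begin{itemize}
\item \emph{Upper bound on capacity, Theorem~\ref{main}.} For all
$\eps\in(0,1/2)$, the interactive capacity is at most
$(1-c\sqrt\eps)(1-h(\eps))$. This proves Haeupler's conjecture for random
noise, and separates the interactive capacity from the Shannon capacity for
every such channel (Corollary~\ref{law}).
\item \emph{Feedback and adversarial noise, Corollaries~\ref{fb} and
\ref{obl}.} Feedback changes the order of the loss. Against an oblivious
adversary the optimal rate is again $1-\Theta(\sqrt\eps)$.
\item \emph{Schemes with an idle symbol, Theorems~\ref{low} and
\ref{high}.} These bound the expected number of transmitted bits when silence
is free but is received as noise. They imply Theorem~\ref{main}, and they are
the reason that it covers adaptive orders of speaking.
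\end{itemize}

Several other ingredients are borrowed. The use of pointer jumping as the
hard protocol, and the tension between checking and wasted bits, go back to
\cite{KR,Hae}. Our change of measure combines two executions of a scheme in
the manner of the cut-and-paste property of communication protocols
\cite{BJKS}. The testing step in the proof of Theorem~\ref{high} follows
\cite{BNRT}.

Section~\ref{notation} collects notation and standard facts, and
Section~\ref{model} defines the model. The results are stated in
Section~\ref{results} and proved in Section~\ref{analysis}.
Section~\ref{conclusion} lists what remains open.

\section{Notation and Preliminaries}\label{notation}

Logarithms are to base two. We write $H$, $I$, and $D$ for entropy, mutual
information, and divergence, $h$ for the binary entropy function, and $\tv$
for total variation distance. The Shannon capacity of the channel is
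$C=1-h(\eps)$.

The first $m$ symbols of a string $z$ are denoted by $z^m$, and $z\oplus e_s$
is $z$ with its $s$th bit flipped. The uniform distribution on bit strings,
of a length clear from the context, is denoted by $\Qs$. The indicator of an
event $\cE$ is $\one(\cE)$. The notation $o(\cdot)$ refers to the limit of
long protocols with $\eps$ fixed.

We use four standard facts. The first two can be found in \cite{CT}; the
first is the data processing inequality applied to an event.

\begin{fact}\label{event}
For any distributions $P,Q$ and any event $\cE$,
\[
D(P\|Q)\ge P(\cE)\log\frac1{Q(\cE)}-1 .
\]
\end{fact}

\begin{fact}[Pinsker]\label{pinsker}
$\tv(P,Q)\le\sqrt{(\ln2/2)D(P\|Q)}$.
\end{fact}

\begin{fact}\label{cont}
If $A,A'$ take values in $\{0,1\}^m$, and the laws of $(A,B)$ and $(A',B')$
are within total variation $\theta$, then
\[
H(A|B)\le H(A'|B')+\theta m+1 .
\]
\end{fact}
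To see this, couple the pairs so that they differ with probability at most
$\theta$, and condition on whether they do.

\begin{fact}\label{edge}
If $Z$ is uniform on $\{0,1\}^L$, $u$ is any function, and $m\le L$, then
\[
\sum_{s=1}^m\pr\big(u(Z)\ne u(Z\oplus e_s)\big)\ge I(Z^m;u(Z)).
\]
\end{fact}
This is a form of the edge-isoperimetric inequality \cite[Chapter~4]{BLM}.
The $s$th term equals the information between $Z_s$ and $u(Z)$ given all
other bits. Since the bits are independent, it is at least
$I(Z_s;u(Z)|Z^{s-1})$, and the chain rule applies.

\section{Model and Performance Criterion}\label{model}

A \emph{node} of depth $d$ is a binary string of length $d$. Among the nodes
of depth less than $n$, Alice owns those of even depth and Bob those of odd
depth. Alice's input $X$ assigns a bit to each of her nodes, and Bob's input
$Y$ assigns a bit to each of his. The \emph{conversation}
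$\Pi\in\{0,1\}^n$ is defined recursively: $\Pi_{d+1}$ is the bit assigned to
the node $\Pi^d$.

This is the pointer jumping protocol. It is alternating, and every
alternating protocol of length $n$ reduces to it, since a party's input
determines its reply to each possible history. Simulating all alternating
protocols is therefore the same as simulating this one.

\begin{defn}[Scheme]\label{scheme}
A scheme lasts $N$ rounds. In each round, each party either sends a bit or
listens. Its action may depend on its input, on what it has heard, and on
private and shared randomness. A party who sends hears nothing. A party who
listens hears the other's bit, flipped with probability $\eps$, or a fair
coin if the other also listens. Flips and coins are independent. At the end
each party outputs an estimate of $\Pi$, and an error occurs if either
estimate is wrong.

The scheme has \emph{fixed order} if each round has exactly one sender,
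designated in advance.
\end{defn}

This is the adaptive model of \cite{GHS}, except that there an adversary
chooses what two simultaneous listeners hear. Fair coins are one option for
that adversary, so our converse applies to that convention as well.

\begin{defn}[Interactive Capacity]
A rate $R>0$ is achievable if for all large $n$ there is a scheme with
$N\le n/R$ rounds, and the error probability, maximized over inputs, tends to
zero as $n\to\infty$. The interactive capacity $\CI(\eps)$ is the supremum of
the achievable rates. With schemes of fixed order only, it is denoted by
$\CF(\eps)$.
\end{defn}

Clearly $\CF(\eps)\le\CI(\eps)$. The best known lower bound for small $\eps$
is the following.

\begin{thm}[Haeupler \cite{Hae}]\label{hae}
There is a constant $c_0$ such that
\[
\CF(\eps)\ge1-c_0\sqrt\eps .
\]
The same rate is achievable with fixed order against an oblivious adversary,
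who chooses in advance a fraction at most $\eps$ of the rounds to flip.
\end{thm}

\section{Main Results}\label{results}

Section~\ref{bounds} gives the bound on capacity and its consequences.
Section~\ref{idle} gives the two more general results from which it follows.

\subsection{Bounds on Interactive Capacity}\label{bounds}

\begin{thm}[Upper Bound on Interactive Capacity]\label{main}
There is a constant $c_1>0$ such that, for all $\eps\in(0,1/2)$,
\[
\CI(\eps)\le(1-c_1\sqrt\eps)\,(1-h(\eps)).
\]
\end{thm}

Since $C\le1$, Theorems~\ref{hae} and~\ref{main} together determine the
relative loss due to interaction up to a constant factor.

\begin{cor}[Square-Root Law]\label{law}
For all $\eps\in(0,1/2)$,
\[
c_1\sqrt\eps\le1-\frac{\CI(\eps)}{C}\le1-\frac{\CF(\eps)}{C}
\le c_0\sqrt\eps .
\]
In particular $\CI(\eps)<C$, and both $\CI(\eps)$ and $\CF(\eps)$ are
$1-\Theta(\sqrt\eps)$ as $\eps\to0$.
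\end{cor}

The scheme behind Theorem~\ref{hae} sends checks and conversation bits in
separate channel uses. Thus blending the two, which gives a qualitative gain
in asynchronous communication \cite{TCW}, can here reduce the loss by at most
a constant factor. The same is true of adapting the order of speaking.

Gelles and Haeupler \cite{GH} showed that, with noiseless feedback,
alternating protocols can be simulated at rate $1-O(h(\eps))$ even if an
adversary flips a fraction $\eps$ of the bits. They noted that the conjecture
would imply a gap between the rates with and without feedback. That gap is
now unconditional.

\begin{cor}[Value of Feedback]\label{fb}
For all sufficiently small $\eps$, noiseless feedback strictly increases the
interactive capacity. It reduces the loss from order $\sqrt\eps$ to
$O(h(\eps))$.
\end{cor}

\begin{cor}[Adversarial Noise]\label{obl}
For schemes of fixed order, the optimal rate against an oblivious adversary
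who flips a fraction at most $\eps$ of the rounds is $1-\Theta(\sqrt\eps)$.
Against an unrestricted adversary it is at most $1-\Omega(\sqrt\eps)$.
\end{cor}

\begin{IEEEproof}[Proof of Corollaries~\ref{fb} and~\ref{obl}]
A channel with crossover probability $\eps$ flips at most a fraction $2\eps$
of the bits, except with vanishing probability. So a scheme that withstands
an adversary with budget $2\eps$ also works over this channel. Apply this to
the scheme of \cite{GH} for Corollary~\ref{fb}. For Corollary~\ref{obl}, apply
it to an arbitrary scheme, with $\eps/2$ in place of $\eps$. In both cases
conclude by Theorems~\ref{hae} and~\ref{main}.
\end{IEEEproof}

The next example shows that frequent changes of speaker do not by themselves
cause a loss.

\begin{exa}
Suppose that the parties hold $m$ independent alternating conversations, each
of a fixed length. They can send the first bits of all of them with one block
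code, then all the second bits, and so on. As $m\to\infty$ this achieves the
rate $C$. A proof of Theorem~\ref{main} must therefore use the fact that a
reply depends on the entire past.
\end{exa}

\subsection{Schemes With an Idle Symbol}\label{idle}

As in \cite{TCW}, we represent silence by an input symbol $\star$ that
produces noise at the output.

\begin{defn}[$\star$-Scheme]
A $\star$-scheme lasts $T$ steps, each with a sender designated in advance.
At step $t$ the sender chooses a symbol in $\{0,1,\star\}$ as a function of
its input and of the bits it has received. Let $S_t$ be this symbol if it is
a bit, and a fresh fair coin if it is $\star$. The other party receives
\[
R_t=S_t\oplus E_t,
\]
where the $E_t$ are independent Bernoulli($\eps$) variables. Each party
estimates $\Pi$ from its input and its received bits.

The inputs $X,Y$ are independent and uniform. The \emph{cost} $K$ is the
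expected number of symbols other than $\star$, and $\eta$ is the probability
that either estimate is wrong.
\end{defn}

In the next two theorems we consider any sequence of $\star$-schemes along
which $n\to\infty$ and $\eta\to0$.

\begin{thm}[Low Noise]\label{low}
There are constants $c,\eps_0\in(0,1/2)$ such that, if $0<\eps\le\eps_0$ and
$T\le4n$, then
\[
\liminf K/n\ge1+c\sqrt\eps .
\]
\end{thm}

The intuition is as follows. If the overhead is much less than $\sqrt\eps$,
a typical stretch of about $1/\sqrt\eps$ steps contains much less than one
bit of redundancy. It then looks like pure noise, with or without an error.
After an error, each party therefore sees something that it could have seen
without one, and carries on. The two proceed along different branches of the
tree, and at least one of them reveals on the order of $1/\sqrt\eps$ input
bits that are not part of $\Pi$. This happens once every $1/\eps$ steps or
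so, which contradicts the assumed overhead.

\begin{thm}[Noise Bounded Away From Zero]\label{high}
For every $\eps_1\in(0,1/2)$ there is $c'\in(0,1)$ such that, if
$\eps_1\le\eps<1/2$ and $T\le4n/C$, then
\[
\liminf K/n\ge(1+c')/C .
\]
\end{thm}

The reason here is simpler. A reply is partly wasted unless the preceding bit
is already known with high confidence, and reaching high confidence in every
single bit takes too long.

\section{Analysis}\label{analysis}

We first deduce Theorem~\ref{main} from Theorems~\ref{low} and~\ref{high}. We
then prove three lemmas that the latter two theorems share.

\subsection{Proof of Theorem~\ref{main}}

Let $R$ be achievable. Take $X,Y$ independent and uniform, and fix the private
and shared randomness so that the average error probability $\eta$ still tends
to zero.

We turn each round into two steps of a $\star$-scheme, one for each party. A
party who sends uses its bit as its symbol, and ignores the bit it receives in
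that round. A party who listens uses $\star$. This reproduces
Definition~\ref{scheme}, with $T=2N$.

Let $N_1$ be the expected number of rounds with exactly one sender. The other
rounds have at most two senders, so $K\le2N-N_1$. To bound $N_1$, let $W_i$ be
what Bob hears in round $i$, a blank if he sends. Whether he listens is
determined by $(Y,W^{i-1})$, so
\[
H(W_i|Y,W^{i-1})\le\pr(\text{Bob listens}).
\]
Conditioning on both inputs and the entire past gives
\begin{align*}
H(W_i|X,Y,W^{i-1})&\ge\pr(\text{both listen})\\
&\quad+h(\eps)\,\pr(\text{only Alice sends}).
\end{align*}
Hence $I(X;W_i|Y,W^{i-1})\le C\,\pr(\text{only Alice sends})$, where the
events refer to round $i$. On the other hand, by Fano's inequality,
\[
I(X;W^N|Y)\ge H(\Pi|Y)-1-\eta n .
\]
Add the corresponding bounds for Alice, and use $H(\Pi|X)+H(\Pi|Y)=n$. This
gives $CN_1\ge n-o(n)$, and therefore
\begin{equation}\label{cost}
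\limsup K/n\le2/R-1/C .
\end{equation}

Choose $\eps_1\le\eps_0$ such that $h(\eps)\le c\sqrt\eps/8$ for
$\eps\le\eps_1$. Suppose first that $\eps\le\eps_1$. If $R>1/2$, then
$T\le4n$, and Theorem~\ref{low} and \eqref{cost} give $2/R-1\ge1+c\sqrt\eps$.
Whether or not $R>1/2$, we obtain
\[
R\le1-c\sqrt\eps/4\le(1-c\sqrt\eps/8)\,C .
\]
Suppose next that $\eps\ge\eps_1$. If $R>C/2$, then $T\le4n/C$, and
Theorem~\ref{high} and \eqref{cost} give $2/R\ge(2+c')/C$. In either case
$R\le(1-c'/4)C$. The theorem follows with $c_1=\min\{c/8,c'/4\}$.
\hfill\IEEEQEDclosed

\subsection{Observers}

Fix a $\star$-scheme, and extend it beyond step $T$ by steps in which $\star$
is sent. We follow the scheme through one of two observers, whose knowledge
after step $t$ is denoted by $G_t$:
\begin{itemize}
\item the \emph{informed} observer has $G_t=(S^t,R^t)$, and so knows where
the flips occurred;
\item the \emph{plain} observer has $G_t=R^t$.
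\end{itemize}
Unless stated otherwise, what follows applies to both.

\begin{lem}\label{product}
Given $G_t$, the inputs $X$ and $Y$ are independent. The conditional law of
$X$ changes only at steps where Alice is the sender, and that of $Y$ only at
steps where Bob is. Moreover, some function of $G_T$ equals $\Pi$ with
probability at least $1-2\eta$.
\end{lem}

\begin{IEEEproof}
The likelihood of $G_t$ is a product with one factor per step, and each factor
involves only the input of the sender. This proves the first two statements.

For the third, draw $Y'$ from the law of $Y$ given $G_T$, and compute Bob's
estimate from $Y'$ and his received bits. Since $(X,Y',G_T)$ has the same law
as $(X,Y,G_T)$, this estimate equals Alice's with probability at least
$1-\eta$. Alice's equals $\Pi$ with probability at least $1-\eta$. The maximum
a posteriori estimate from $G_T$ does at least as well.
\end{IEEEproof}

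Write $X\sim v$ if $X$ agrees with the node $v$ at all of Alice's nodes on the
path to $v$, and define $Y\sim v$ likewise. Let
\[
\alpha_t(v)=\pr(X\sim v|G_t),\qquad\beta_t(v)=\pr(Y\sim v|G_t).
\]
The conversation passes through $v$ exactly when $X\sim v$ and $Y\sim v$. By
Lemma~\ref{product}, this has conditional probability
$p_t(v)=\alpha_t(v)\beta_t(v)$.

Fix an even integer $M$, and let $J=\lfloor n/M\rfloor$. A \emph{level-$j$
node} is a node of depth $jM$, and $U_j=\Pi^{jM}$ is the true one. For
$0\le j<J$, let $B_j$ be the input bits at all nodes of depths
$jM,\dots,(j+1)M-1$, and let $B_{<j}=(B_0,\dots,B_{j-1})$. Note that $B_{<j}$
determines $U_j$.

For a level-$j$ node $v$, let $B[v]$ be the part of $B_j$ in the subtree
rooted at $v$. It consists of Alice's part $X[v]$ and Bob's part $Y[v]$. A
path from $v$ to level $j+1$ reads $M/2$ bits of each. Define
\begin{align*}
\kappa_t(v)&=D\big(\pr(B[v]\in\cdot\,|G_t,B_{<j})\,\big\|\,\Qs\big),\\
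w_j&=\ex\sum_{v\ne U_j}\kappa_T(v),
\end{align*}
where the sum is over level-$j$ nodes. Thus $w_j$ is the information revealed
about subtrees that the conversation does not enter.

By convexity of divergence, $\kappa_t(v)$ is a nonnegative submartingale with
respect to $(G_t,B_{<j})$. It is constant for $t\ge T$. Hence, for any
stopping times $\tau_v$ of the observer,
\begin{equation}\label{stop}
w_j\ge\sum_v\ex\big[\kappa_{\tau_v}(v)\,\one(\tau_v<\infty,\ v\ne U_j)\big].
\end{equation}

For the informed observer, we also define the \emph{redundancy} $d_t$ of step
$t$. It is the divergence from a fair coin of the law of $S_t$ given
$G_{t-1}$, and is a function of $G_{t-1}$.

\begin{lem}\label{budget}
For the informed observer,
\[
\sum_t\ex d_t+\sum_jw_j\le K-n+o(n).
\]
For the plain observer, $\sum_jw_j\le CK-n+o(n)$.
\end{lem}

\begin{IEEEproof}
Given $(X,Y,G_{t-1})$, the symbol chosen at step $t$ is determined. For the
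informed observer, $E_t$ is independent of $(X,Y,G_{t-1},S_t)$, so step $t$
contributes
\begin{multline*}
H(S_t|G_{t-1})-H(S_t|X,Y,G_{t-1})\\
=1-\ex d_t-\pr(\text{$\star$ is sent at step $t$})
\end{multline*}
to $I(X,Y;G_T)$. Therefore $I(X,Y;G_T)=K-\sum_t\ex d_t$. For the plain
observer, step $t$ contributes at most $C$ times the probability that its
symbol is not $\star$, so $I(X,Y;G_T)\le CK$.

For a lower bound on the same quantity, note that divergence from a product
distribution is at least the sum of the marginal divergences. Thus
\[
I(B_j;G_T|B_{<j})\ge w_j+\ex\kappa_T(U_j).
\]
The $M$ bits that lead from $U_j$ to $U_{j+1}$ are a function of $B[U_j]$, and
are uniform when $B[U_j]$ is. By data processing,
\[
\ex\kappa_T(U_j)\ge M-H(U_{j+1}|U_j,G_T).
\]
Summing over $j$ gives
\[
I(X,Y;G_T)\ge\sum_jw_j+JM-H(U_J|G_T).
\]
The last term is $o(n)$ by Lemma~\ref{product} and Fano's inequality.
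\end{IEEEproof}

Fix $\delta\in(0,1/4)$. Let $\sigma_j$ be the first time $t$ at which some
level-$j$ node $v$ satisfies both $\alpha_t(v)>1-\delta$ and
$\beta_t(v)>1-\delta$, with $\sigma_j=\infty$ if there is none. Such a node has
$p_t(v)>1/2$, so it is unique, and we call it $V_j$.

The times $\sigma_j$ are nondecreasing in $j$, and are at most $T$ when
finite. On $\{\sigma_j<\infty\}$,
\begin{equation}\label{correct}
\pr(V_j\ne U_j|G_{\sigma_j})\le2\delta .
\end{equation}
If $\sigma_J=\infty$, then $p_T(v)\le1-\delta$ for all level-$J$ nodes. So
Lemma~\ref{product} and Markov's inequality give
\begin{equation}\label{finite}
\pr(\sigma_J=\infty)\le2\eta/\delta=o(1).
\end{equation}

The next lemma says that when level $j$ is decoded, little is known about at
least one party's bits just below it. When $\beta_t(v)>0$, let
\[
k^Y_t(v)=D\big(\pr(Y[v]\in\cdot\,|G_t,Y\sim v)\,\big\|\,\Qs\big),
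\]
and define $k^X_t(v)$ symmetrically. On $\{\sigma_j<\infty\}$, let $k_j$ be the
smaller of $k^X_{\sigma_j}(V_j)$ and $k^Y_{\sigma_j}(V_j)$.

\begin{lem}\label{fresh}
For $1\le j<J$ and $\theta>0$,
\[
\pr(\sigma_j<\infty,\ k_j>\theta)\le\frac{3w_j}{\delta\theta}.
\]
\end{lem}

\begin{IEEEproof}
For a level-$j$ node $v$, let $\tau_v$ be the first time $t$ at which
\begin{equation}\label{early}
\alpha_t(v)\le1-\delta,\quad\beta_t(v)>1-\delta,\quad k^Y_t(v)>\theta .
\end{equation}
Note that $\sigma_j\ge1$. Suppose that $k_j>\theta$ and that Alice is the
sender at step $\sigma_j$. This step does not change the law of $Y$, so the
last two conditions in \eqref{early} hold for $V_j$ at time $\sigma_j-1$. The
first then holds too, by the minimality of $\sigma_j$. Hence
$\tau_{V_j}<\infty$.

The event $\{X\not\sim v,\ Y\sim v\}$ is determined by $B_{<j}$, and implies
$v\ne U_j$. Bound $\kappa_t(v)$ from below by the divergence of the marginal
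of $Y[v]$. By Lemma~\ref{product}, this marginal does not depend on Alice's
part of $B_{<j}$. Averaging over Bob's part and using convexity,
\begin{multline*}
\ex\big[\kappa_t(v)\one(X\not\sim v,\ Y\sim v)\,\big|\,G_t\big]\\
\ge(1-\alpha_t(v))\,\beta_t(v)\,k^Y_t(v).
\end{multline*}
At $t=\tau_v$ the right-hand side is at least $\delta(1-\delta)\theta$. So
\eqref{stop} gives
\[
\sum_v\pr(\tau_v<\infty)\le\frac{w_j}{\delta(1-\delta)\theta}.
\]
The case where Bob is the sender is symmetric, and $2/(1-\delta)\le3$.
\end{IEEEproof}

\subsection{Proof of Theorem~\ref{low}}

We use the informed observer, with
\[
\delta=10^{-5},\qquad c=\delta^4,\qquad\eps_0=\delta^4/256 .
\]
Let $M$ be a multiple of $8$ between $1/\sqrt\eps$ and $2/\sqrt\eps$, and set
\[
L_1=32M,\qquad L=8M/\delta,\qquad r=c\sqrt\eps .
\]
For $\eps\le\eps_0$ these choices ensure that
\begin{equation}\label{params}
M\ge16/\delta^2,\qquad\eps L\le\delta,\qquad rM\le2\delta^4 .
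\end{equation}

Suppose, for a contradiction, that $K\le(1+r)n$ along a subsequence, and take
$n$ large in it. Write $\avg{\cdot}$ for the average over $2\le j\le J-2$. By
Lemma~\ref{budget},
\begin{equation}\label{small}
\sum_t\ex d_t+\sum_jw_j\le2rM(J-3).
\end{equation}
In particular, the averages of $w_{j-1}$, $w_j$, and $w_{j+1}$ are at most
$2rM$.

We examine the scheme on the events
\[
\cG_j=\{\sigma_j<\infty,\ \sigma_j-\sigma_{j-1}>M/8\}.
\]
\emph{Window $j$} consists of the $L$ steps that follow $\sigma_j$. A party's
\emph{view} of the window is the string in $\{0,1\}^L$ that lists $S_t$ at the
steps where it is the sender and $R_t$ at the other steps. The two views
differ exactly at the flips. The window is \emph{clean} if it has no flips.
Given $G_{\sigma_j}$, this has probability at least $1-\eps L\ge1-\delta$.

Fix a value of $G_{\sigma_j}$ in $\cG_j$. Let $P$ denote probability given this
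value and given that the window is clean, and let $Z$ be the common view. Let
$v(z)$ be a most likely value of $U_{j+2}$ under $P$ given $Z=z$, chosen
arbitrarily if $P(Z=z)=0$. Let $u(z)$ be the level-$(j+1)$ ancestor of $v(z)$.
Define
\begin{align*}
I_j&=I_P(Z^{L_1};U_{j+1}),\\
\varphi_j&=P(v(Z)\ne U_{j+2}),\\
D_j&=D(P_Z\|\Qs).
\end{align*}

Now suppose instead that the window has exactly one flip, at position
$s\le L_1$. Let $z$ be Alice's view and $z'=z\oplus e_s$ Bob's. Define
$q_{j,s}$ as the conditional probability that
\begin{equation}\label{miss}
u(z)\ne u(z'),\qquad X\sim v(z),\qquad Y\sim v(z').
\end{equation}
This is the miss event: the parties have followed two different branches for
at least $M$ further bits. The quantities $I_j,\varphi_j,D_j,q_{j,s}$ are
functions of $G_{\sigma_j}$, and we set them to zero outside $\cG_j$.

The proof rests on three claims. The first says that a clean window
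typically advances the conversation, and yet looks like noise.

\begin{claim}\label{c1}
\[
\avg{\ex I_j}\ge\frac{3M}{16}-1,\quad\avg{\ex\varphi_j}\le4\delta,\quad
\avg{\ex D_j}\le\delta^2 .
\]
\end{claim}

The second says that in such a window a flip is often missed.

\begin{claim}\label{c2}
\[
\sum_{s=1}^{L_1}q_{j,s}\ge I_j-1-L_1\big(3\varphi_j+7\sqrt{D_j}\big).
\]
\end{claim}

The third says that a miss wastes about $M/2$ bits.

\begin{claim}\label{c3}
\[
w_{j+1}\ge\eps(1-\eps)^{L-1}
\Big(\frac M2\sum_{s=1}^{L_1}\ex q_{j,s}-2L_1\Big).
\]
\end{claim}

We first show that the claims imply the theorem. By Claims~\ref{c1}
and~\ref{c2} and Jensen's inequality,
\[
\Big\langle\sum_s\ex q_{j,s}\Big\rangle
\ge\frac{3M}{16}-2-32M\cdot19\delta\ge\frac M8 .
\]
Claim~\ref{c3} and \eqref{params} then give
\[
\avg{w_{j+1}}\ge\frac\eps2\Big(\frac{M^2}{16}-64M\Big)
\ge\frac{\eps M^2}{64}\ge\frac1{64}.
\]
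This contradicts $\avg{w_{j+1}}\le2rM\le4\delta^4$.

\begin{IEEEproof}[Proof of Claim~\ref{c1}]
We begin by showing that $U_{j+1}$ is usually far from known at time
$\sigma_j$. Let
\[
\cF_j=\{\sigma_j<\infty,\ p_{\sigma_j}(U_{j+1})\le2^{-M/4}\}.
\]
Condition on a value of $G_{\sigma_j}$ with $k_j\le\delta M$, say with
$k^Y_{\sigma_j}(V_j)\le\delta M$. Fewer than $2^{M/4}$ level-$(j+1)$ nodes have
$p_{\sigma_j}(v)>2^{-M/4}$. Consider the event that $Y[V_j]$ agrees with the
path from $V_j$ to one of these nodes. Under $\Qs$ it has probability at most
$2^{M/4}2^{-M/2}$. By Fact~\ref{event}, its probability given $G_{\sigma_j}$
and $Y\sim V_j$ is at most $4\delta+4/M\le5\delta$. With \eqref{correct}, this
shows that $\cF_j$ fails with conditional probability at most $7\delta$.

By Lemma~\ref{fresh}, the average probability that $\sigma_j<\infty$ and
$k_j>\delta M$ is at most $6r/\delta^2\le\delta/2$. Using \eqref{finite}, we
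conclude that
\begin{equation}\label{F}
\avg{\pr(\cF_j^c)}\le8\delta,\qquad\avg{\pr(\cF_{j-1}^c)}\le8\delta .
\end{equation}

Next we bound the probability that $\cG_j$ fails. Condition on
$G_{\sigma_{j-1}}$ and on the next $M/8$ noise variables $E_t$, which are
independent of the inputs. On $\{\sigma_j\le\sigma_{j-1}+M/8\}$ the node $V_j$
is determined by $M/8$ further bits, so it has at most $2^{M/8}$ possible
values. Therefore
\[
\pr(\cF_{j-1},\ \sigma_j\le\sigma_{j-1}+M/8,\ V_j=U_j)\le2^{-M/8}\le\delta .
\]
Together with \eqref{correct}, \eqref{finite}, and \eqref{F}, this gives
\begin{equation}\label{G}
\avg{\pr(\cG_j^c)}\le12\delta .
\end{equation}

When $\sigma_J<\infty$, the gaps $\sigma_{j+1}-\sigma_j$ sum to at most
$T\le4n$. So at most $4n/L_1$ indices have $\sigma_{j+1}>\sigma_j+L_1$, and at
most $8n/L$ have $\sigma_{j+2}>\sigma_j+L$. Hence
\begin{align}
\avg{\pr(\sigma_{j+1}>\sigma_j+L_1)}&\le1/8+o(1),\label{t1}\\
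\avg{\pr(\sigma_{j+2}>\sigma_j+L)}&\le\delta+o(1).\label{t2}
\end{align}

We can now prove the three bounds. For the first, let
\[
\cE_j=\cF_j\cap\{\sigma_{j+1}\le\sigma_j+L_1,\ V_{j+1}=U_{j+1}\}.
\]
By \eqref{correct}, \eqref{finite}, and \eqref{F}--\eqref{t1},
$\avg{\pr(\cG_j\cap\cE_j)}\ge7/8-23\delta$. Conditioning on a clean window
lowers a probability by at most $\delta$, so
$\avg{\ex[\one(\cG_j)P(\cE_j)]}\ge3/4$.

Under $P$, the event $\cE_j$ is determined by $(Z^{L_1},U_{j+1})$. It requires
$U_{j+1}$ to equal a node that is a function of $Z^{L_1}$ and has
$P$-probability at most $2^{-M/4}$. Under the product of the two marginals it
therefore has probability at most $2^{-M/4}$. Fact~\ref{event} gives
$I_j\ge P(\cE_j)M/4-1$ on $\cG_j$, and the first bound follows.

For the second bound, note that in a clean window $V_{j+2}$ is a function of
$Z$ whenever $\sigma_{j+2}\le\sigma_j+L$. So $\varphi_j$ is at most the
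$P$-probability that $\sigma_{j+2}>\sigma_j+L$ or $V_{j+2}\ne U_{j+2}$.
Conditioning on a clean window raises a probability by a factor at most
$1/(1-\delta)$. By \eqref{correct} and \eqref{t2},
$\avg{\ex\varphi_j}\le4\delta$.

For the third bound, recall that $E_t,E_{t+1},\dots$ are independent of
$(G_{t-1},S_t)$. So the chain rule gives, on $\cG_j$,
\[
D_j=\ex_P\sum_{t=\sigma_j+1}^{\sigma_j+L}d_t
\le2\,\ex\Big[\sum_{t=\sigma_j+1}^{\sigma_j+L}d_t\,\Big|\,G_{\sigma_j}\Big].
\]
The times $\sigma_j$ for which $\cG_j$ holds are more than $M/8$ apart. Each
step thus belongs to at most $8L/M+1\le65/\delta$ of their windows. By
\eqref{small} and \eqref{params},
\[
\avg{\ex D_j}\le260\,rM/\delta\le520\,\delta^3\le\delta^2 .
\]
\end{IEEEproof}

\begin{IEEEproof}[Proof of Claim~\ref{c2}]
The claim is trivial outside $\cG_j$. Fix a value of $G_{\sigma_j}$ in $\cG_j$,
let $\mu$ and $\nu$ be the conditional laws of $X$ and $Y$, and put
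$\gamma=\sqrt{D_j}$.

For $z\in\{0,1\}^L$, let $f_A(z|x)$ be the probability that Alice, with input
$x$, produces the bits of $z$ at her steps when she receives the bits of $z$
at Bob's steps. Define $f_B(z|y)$ likewise. If the flip pattern in the window
is $e$, then the inputs are $(x,y)$ and Alice's view is $z$ with probability
\begin{equation}\label{splice}
\mu(x)f_A(z|x)\cdot\nu(y)f_B(z\oplus e|y).
\end{equation}
Because there is no feedback, $f_A$ and $f_B$ do not depend on $e$.

Let $L_A$ and $L_B$ be the numbers of Alice's and Bob's steps in the window,
and put
\begin{align*}
a(z)&=2^{L_A}\sum_x\mu(x)f_A(z|x),\\
b(z)&=2^{L_B}\sum_y\nu(y)f_B(z|y).
\end{align*}
Then $P_Z=ab\,\Qs$. Also $a\,\Qs$ is a probability distribution, namely the law
of Alice's view when Bob is replaced by pure noise. The same holds for
$b\,\Qs$. We have
\begin{align*}
D_j&=\ex_P\log a(Z)+\ex_P\log b(Z)\\
&=D(P_Z\|b\,\Qs)+D(P_Z\|a\,\Qs).
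\end{align*}
By Fact~\ref{pinsker}, each of $\Qs$, $a\,\Qs$, and $b\,\Qs$ is within total
variation $\gamma$ of $P_Z$. Hence
\[
\ex_{\Qs}(1-a)^+\le2\gamma,\qquad\ex_{\Qs}(1-b)^+\le2\gamma .
\]

With one flip at position $s$, Alice's view has the law
$P_s(z)=a(z)b(z\oplus e_s)\Qs(z)$, by \eqref{splice}. For nonnegative numbers,
$(1-ab)^+\le(1-a)^++(1-b)^+$. Since $\Qs$ is invariant under flipping a bit,
\begin{equation}\label{change}
\tv(P_s,\Qs)\le4\gamma .
\end{equation}
Thus a window with one flip also looks like noise.

Let $\varphi(z)=P(v(z)\ne U_{j+2}|Z=z)$, with $\varphi(z)=1$ if $P_Z(z)=0$.
Suppose that the window has its single flip at $s$ and that the views are $z$
and $z'=z\oplus e_s$. By \eqref{splice}, the inputs are then independent. If
$P_Z(z)$ and $P_Z(z')$ are positive, $X$ has the same law as in a clean window
with view $z$, and $Y$ the same law as in a clean window with view $z'$. In
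all cases, therefore, \eqref{miss} has conditional probability at least
\[
\one(u(z)\ne u(z'))\,(1-\varphi(z))(1-\varphi(z')).
\]
This function takes values in $[0,1]$. Use \eqref{change} to replace $P_s$ by
$\Qs$, and then $\ex_{\Qs}\varphi\le\varphi_j+\gamma$, to get
\begin{equation}\label{qs}
q_{j,s}\ge\Qs\big(u(Z)\ne u(Z\oplus e_s)\big)-2\varphi_j-6\gamma .
\end{equation}

Finally, the law of $(Z^{L_1},u(Z))$ under $\Qs$ is within total variation
$\gamma+\varphi_j$ of the law of $(Z^{L_1},U_{j+1})$ under $P$. By
Facts~\ref{edge} and~\ref{cont},
\begin{align*}
&\sum_{s=1}^{L_1}\Qs\big(u(Z)\ne u(Z\oplus e_s)\big)\\
&\qquad\ge L_1-H_{\Qs}(Z^{L_1}|u(Z))\\
&\qquad\ge L_1-H_P(Z^{L_1}|U_{j+1})-L_1(\gamma+\varphi_j)-1\\
&\qquad\ge I_j-L_1(\gamma+\varphi_j)-1 .
\end{align*}
Summing \eqref{qs} over $s$ completes the proof.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Claim~\ref{c3}]
Let $\tau=\sigma_j+L$. Suppose that $\cG_j$ holds, that window $j$ has exactly
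one flip, at a position $s\le L_1$, and that $u(z)\ne u(z')$. These conditions
and the views $z,z'$ are determined by $G_\tau$. Put
\[
\pi=\pr\big(X\sim v(z),\ Y\sim v(z')\,\big|\,G_\tau,B_{<j+1}\big).
\]
The event $X\sim v(z)$ prescribes $M/2$ bits of $B[u(z)]$, and the event
$Y\sim v(z')$ prescribes $M/2$ bits of $B[u(z')]$. By Fact~\ref{event}, both
$\kappa_\tau(u(z))$ and $\kappa_\tau(u(z'))$ are at least $\pi M/2-1$. At least
one of the two nodes differs from $U_{j+1}$, so
\[
\sum_{v\ne U_{j+1}}\kappa_\tau(v)\ge\pi M/2-2 ,
\]
the sum being over level-$(j+1)$ nodes.

In all other cases we bound this sum by zero. Given $G_{\sigma_j}$, each
single-flip pattern has probability $\eps(1-\eps)^{L-1}$, and the patterns are
mutually exclusive. Taking expectations and applying \eqref{stop} at level
$j+1$, with $\tau_v=\tau$ for all $v$, gives the claim.
\end{IEEEproof}

\subsection{Proof of Theorem~\ref{high}}

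We use the plain observer, with $M=2$. Let
\[
m=\lceil16/C\rceil,\qquad C_1=(1-2\eps)\log\frac{1-\eps}{\eps}.
\]
We have $C_1\le(1-2\eps)^2/(\eps\ln2)$, and Fact~\ref{pinsker} gives
$C\ge(1-2\eps)^2/(2\ln2)$. Hence $mC_1\le17C_1/C\le34/\eps_1$. Choose
$\delta\in(0,1/16)$, depending only on $\eps_1$, such that
\begin{equation}\label{deltachoice}
\frac{34/\eps_1+1}{\log(1/(8\delta))}\le\frac18 .
\end{equation}

Let $1\le j<J$, and condition on a value of $G_{\sigma_j}$ with $k_j\le1/8$.
Every level-$(j+1)$ node then has $p_{\sigma_j}(v)\le3/4$. For nodes not below
$V_j$ this follows from \eqref{correct}. A node below $V_j$ prescribes one bit
of $X[V_j]$ and one of $Y[V_j]$, so it follows from Fact~\ref{pinsker}.

We can therefore split the level-$(j+1)$ nodes into two classes, labeled $0$
and $1$, each of conditional probability at least $1/4$. Take as class $0$ a
single node of probability at least $1/4$ if there is one. Otherwise add nodes
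to class $0$ until its probability first reaches $1/4$.

Let $Q_i$ be the law of the next $m$ received bits, given that $U_{j+1}$ is in
class $i$. Whatever the past and the inputs, a received bit equals one with
probability between $\eps$ and $1-\eps$. By the chain rule,
\[
D(Q_i\|Q_{1-i})\le mC_1 .
\]

Let $\cE_i$ be the event that $\sigma_{j+1}\le\sigma_j+m$ and $V_{j+1}$ is in
class $i$. By \eqref{correct}, $Q_{1-i}(\cE_i)\le8\delta$. Fact~\ref{event} and
\eqref{deltachoice} then give $Q_i(\cE_i)\le1/8$. Using \eqref{correct} once
more,
\[
\pr(\sigma_{j+1}\le\sigma_j+m\,|\,G_{\sigma_j})\le1/8+2\delta\le1/4 .
\]
Lemma~\ref{fresh} with $\theta=1/8$ removes the condition on $k_j$:
\begin{equation}\label{slow}
\pr(\sigma_{j+1}\le\sigma_j+m<\infty)\le1/4+24w_j/\delta .
\end{equation}

On the other hand, when $\sigma_J<\infty$, at most $T/m\le n/4$ of the gaps
$\sigma_{j+1}-\sigma_j$ exceed $m$. Since $J=\lfloor n/2\rfloor$,
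\eqref{finite} shows that the left-hand side of \eqref{slow}, summed over $j$,
is at least $n/4-o(n)$. It follows that
\[
\sum_jw_j\ge\delta n/192-o(n).
\]
By Lemma~\ref{budget}, $CK\ge(1+\delta/192)n-o(n)$, which proves the theorem
with $c'=\delta/192$.
\hfill\IEEEQEDclosed

\section{Concluding Remarks}\label{conclusion}

We have shown that an alternating conversation over a binary symmetric channel
loses a fraction of order $\sqrt\eps$ of the Shannon capacity. At low noise the
converse weighs two costs against each other. One is the redundancy that makes
the transmitted bits distinguishable from noise. The other is the information
spent on a wrong branch while an error goes unnoticed. The absence of feedback
enters only through \eqref{splice}, which lets us assemble a window with one
flip from two clean windows.

Three questions remain. First, we have determined the order of the loss but
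not its constant, and the constants in our proof are far from those of known
schemes. We do not know whether $(1-\CI(\eps))/\sqrt\eps$ has a limit as
$\eps\to0$. Second, our converse assumes a vanishing error probability, and
we have not proved a strong converse. Third, Haeupler \cite{Hae} also
conjectured that the optimal rate against an unrestricted adversary is
$1-\Theta(\sqrt{\eps\log\log(1/\eps)})$, and gave a scheme with that rate.
Corollary~\ref{obl} comes within a factor $\sqrt{\log\log(1/\eps)}$ of this
loss, but does not settle that second conjecture.

\end{document}
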